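\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\Fa}{\mathcal F}
\newcommand{\Ta}{\mathcal T}
\newcommand{\Oa}{\mathcal O}
\newcommand{\avg}[1]{\langle#1\rangle}
\newcommand{\supp}{\operatorname{supp}}

\title{Parabolic homogenization with pinning in general periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the heat equation with the Neumann condition $\pt_1u=f(x'/\ep,u/\ep)$ homogenizes for every periodic $f$, in every dimension. Feldman and Huang treated the case $f=f(u)$ and left the general case open. We also prove that the periodic flame propagation problem homogenizes in every dimension, for generic and for star-shaped data, without excluding pinning. Both results follow from a contact principle which compares solutions at two unrelated scales and is proved by means of finite games. Finally, we show that the limit of the Neumann problem need not be rate independent: under a stress strictly inside the pinning interval, a facet can creep at a speed inversely proportional to its length.
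\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the limit $\ep\to0$ of
\begin{equation}\label{e.main}
\begin{cases}
\pt_tu^\ep=\Delta u^\ep&\text{in }D^+:=B_1^+\times(0,\infty),\\
\pt_1u^\ep=f(x'/\ep,u^\ep/\ep)&\text{on }D':=B_1'\times(0,\infty).
\end{cases}
\end{equation}
Here $x=(x_1,x')\in\R^d$ with $d\ge2$, $B_1^+=B_1\cap\{x_1>0\}$, $B_1'=B_1\cap\{x_1=0\}$, and $f$ is H\"older continuous and $\Z^d$-periodic. The graph of $u^\ep$ models an interface which meets a patterned wall along a contact line. Dirichlet data are prescribed on $\pt_p^+D:=\overline{D^+}\setminus(D^+\cup D')$.

Feldman and Huang \cite{FH} associated with $f$ a pinning interval $[Q_*(p),Q^*(p)]$. It consists of the normal slopes of the plane-like steady states with tangential slope $p$. For laminar media, $f=f(u)$, they proved that $u^\ep$ converges to a solution of the heat equation with a rate independent boundary law. Formally this law reads
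\begin{equation}\label{e.law}
\pt_1u\in[Q_*(\nabla'u),Q^*(\nabla'u)],\qquad \pt_1u=Q^*\ \text{ if }\pt_tu>0,\qquad \pt_1u=Q_*\ \text{ if }\pt_tu<0.
\end{equation}
Their comparison principle uses the fact that, in laminar media, the interval is a single point for every $p\neq0$. For general $f$ they showed that the inclusion in \eqref{e.law} passes to the limit, but the inclusion does not determine $u$. They left homogenization open; see the beginning of Section 3 and Remark 6.6 in \cite{FH}. Our first result settles the question.

\begin{theorem}\label{t.hom}
Let $g\in C(\pt_p^+D)$ and let $u^\ep$ solve \eqref{e.main} with $u^\ep=g$ on $\pt_p^+D$. As $\ep\to0$, the whole family $u^\ep$ converges locally uniformly on $\overline{D^+}$ to a limit which depends only on $f$ and $g$.
\end{theorem}

Call $u$ an \emph{effective solution} if it is a locally uniform limit on $\overline{D^+}$ of solutions of \eqref{e.main} along some sequence $\ep_j\to0$. Theorem \ref{t.hom} follows from a comparison principle.

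\begin{theorem}\label{t.comp}
Let $u$ and $v$ be effective solutions, possibly along different sequences. If $u\le v$ on $\pt_p^+D$, then $u\le v$ on $\overline{D^+}$.
\end{theorem}

Problem \eqref{e.main} is a simplified model of the parabolic Bernoulli, or flame propagation, problem. Our method also applies to the flame model of Caffarelli, Lee and Mellet \cite{CLM1,CLM2},
\begin{equation}\label{e.flame}
\pt_tu^\ep=\Delta u^\ep-\frac1\ep\Lambda\Big(\frac x\ep\Big)\beta\Big(\frac{u^\ep}\ep\Big)\quad\text{in }\R^d\times(0,\infty).
\end{equation}
Here $\Lambda$ is positive, Lipschitz and $\Z^d$-periodic. The function $\beta$ is Lipschitz, positive on $(0,1)$, zero elsewhere, and nondecreasing on $[0,z_0]$ for some $z_0\in(0,1)$. After multiplying $u^\ep$ by a constant, this covers any fixed ratio between the flame width and the period, however small. Initial data are nonnegative, Lipschitz and compactly supported. We write $u_0\prec v_0$ if $u_0<v_0$ on $\supp u_0$.

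\begin{theorem}\label{t.flame}
Let $u$ and $v$ be locally uniform limits of solutions of \eqref{e.flame} with initial data $u_0\prec v_0$, possibly along different sequences $\ep\to0$. Then $u\le v$. Consequently, the whole family of solutions converges locally uniformly as $\ep\to0$ in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item For all but countably many members of any family of data with $u_{0,h}\prec u_{0,h'}$ for $h<h'$.
\item For star-shaped data, meaning that $u_0\prec\lambda u_0(\cdot/\lambda)$ for all $\lambda>1$.
\end{enumerate}
\end{theorem}

We do not derive an explicit effective boundary condition, nor a rate of convergence. The next theorem shows that the expected condition \eqref{e.law} is false in general. Call $\Phi$ an \emph{upper barrier} if every effective solution with $u\le\Phi$ on $\pt_p^+D$ satisfies $u\le\Phi$ everywhere.

\begin{theorem}\label{t.rate}
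Let $d=2$. There are a Lipschitz periodic $f$ and constants $\sigma_0,\kappa,c,C>0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $Q_*(p)<\sigma_0$ and $Q^*(p)\ge3\sigma_0$ for $|p|\le4\kappa$.
\item For every $\sigma\in[\sigma_0,2\sigma_0]$, the effective solution with the time independent data $g=\sigma x_1+\kappa(x_2^2-x_1^2)$ satisfies
\[ct^{2/3}\le u(0,t)\le Ct^{2/3}\quad\text{for }0\le t\le c.\]
\item For $0<w\le\frac14$ let
\[\Phi_w=3\sigma_0x_1+2\kappa(|x_2|-w)_+^2-2\kappa x_1^2+2\kappa w^2.\]
Then $\Phi_w+Vt$ is an upper barrier if $V\ge C/w$, and it is not an upper barrier if $0\le V\le c/w$.
\end{enumerate}
\end{theorem}

In (ii), $g$ is harmonic and $\pt_1g$ lies strictly inside the pinning interval on $B_1'$, so \eqref{e.law} predicts no motion. In (iii), the functions $\Phi_w+Vt$ with $V>0$ are supercaloric and differ only by a change of the time scale. No rate independent boundary law can distinguish between them.

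\subsection{Creep and the contact principle}
In the example, one period of the medium consists of two layers. The first layer can be filled only from left to right, and the second only from right to left. A uniformly tilted contact line is therefore pinned. At the bottom of a valley, however, the two slopes feed the two layers in turn. A step crosses a facet of length $w$ in a time of order $\ep w$ and raises it by a height of order $\ep$. The facet thus rises at a speed of order $1/w$, as in crystalline curvature flow \cite{AG}.

In higher dimensions such mechanisms may act along every rational direction, and we do not try to classify them. Instead we compare a solution at scale $\ep$ directly with a solution at scale $\ep'$. Theorem \ref{t.contact} says that if the two come into contact macroscopically, then there is a pair of nearby points at which their blow-ups touch, in the same phase of the medium. The maximum principle then finishes the argument as if the scales were equal.

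To prove the contact principle we encode one solution as a game on a periodic graph, and show that the winner does not depend on the scale. A cycle in the graph can be repeated, so its effect can be transferred from one scale to another. The paths between cycles cannot be repeated, and over $\ep^{-2}$ steps they have a macroscopic effect, which is the creep above. They form a new game that lasts only $\ep^{-1}$ steps. Reducing once more gives a finite game which does not involve $\ep$.

\subsection{Literature}
The closest work is \cite{FH}, from which we take the setting and the use of tangential sup-convolutions. For the emergence of rate independence from wiggly energies in ODE models, see \cite{M}.

For the stationary Bernoulli problem, the pinning interval and its discontinuities were studied by Caffarelli and Lee \cite{CL} and Feldman \cite{F}, and on the lattice by Feldman and Smart \cite{FS}. The convergence results there rely on comparison principles for a limit equation in convex or planar settings; see also \cite{FP}. Kim \cite{K2} homogenized a contact line model with finite mobility. For flame propagation with pinning, \cite{CLM1,CLM2} treat pulsating fronts and the one-dimensional problem; see the discussion in \cite[Section 1.2]{FH}. We know of no earlier convergence theorem for general solutions of \eqref{e.flame} in several dimensions. Our Section \ref{s.flame} uses space-time sup-convolutions in the spirit of \cite{K1} and boundary expansions as in \cite{CS}.

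First-cycle games go back to Ehrenfeucht and Mycielski \cite{EM}; see also \cite{AR}. Jurdzi\'nski, Lazi\'c and Schmitz \cite{JLS} built strategies for energy games by storing a simple path together with counters for the cycles. We borrow this device. Its iteration and its use to compare two scales appear to be new. Deterministic games for parabolic equations were introduced in \cite{KS}. Periodic reaction-diffusion fronts that are blocked in only one direction were constructed in \cite{DG}.

\subsection{Organization of the paper}
Section \ref{s.prelim} fixes notation. Section \ref{s.contact} proves the contact principle. Section \ref{s.neumann} proves Theorems \ref{t.hom} and \ref{t.comp}, Section \ref{s.flame} proves Theorem \ref{t.flame}, and Section \ref{s.example} proves Theorem \ref{t.rate}. The regularity estimates are collected in Appendix \ref{s.app}.

\section{Preliminaries}\label{s.prelim}

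\subsection{Notations}
\begin{itemize}
\item A solution of \eqref{e.main} is continuous on $\overline{D^+}$ and caloric in $D^+$, and $\pt_1u^\ep$ extends continuously to $D'$. Solutions exist by Perron's method and parabolic regularity, as in \cite[Remark 6.2]{FH}. If they are not unique, our results hold for any choice.
\item The \emph{blow-ups} of functions $u_j$ at points $(x_j,t_j)$ and scales $\ep_j$ are $\ep_j^{-1}u_j(x_j+\ep_jy,t_j+\ep_j^2s)$, considered for $s\le0$.
\item Constants $c,C$ never depend on $\ep$ or $j$. In proofs by contradiction we pass to subsequences without mention.
\end{itemize}

\subsection{A maximum principle}

\begin{lemma}\label{l.liouville}
Let $W$ be continuous and bounded above on $\{y_1\ge0\}\times(-\infty,0]$, and subcaloric in the interior. If $W\le0$ on $\{y_1=0\}$, then $W\le0$.
\end{lemma}

\begin{proof}
On $\{s>-S\}$ compare $W$ with $(\sup W)_+\operatorname{erf}(y_1/\sqrt{4(s+S)})$, and let $S\to\infty$.
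\end{proof}

\section{The contact principle}\label{s.contact}

Fix integers $m,N\ge1$ and let $\mathbb L_N=N^{-1}\Z^m$. The \emph{phase} of a point $P=(X,t)\in\ep\mathbb L_N\times\R$ is the class of $X/\ep$ modulo $\Z^m$. A \emph{move} is a pair $(y,s)\in\mathbb L_N\times N^{-1}\Z$ with $|y|\le N$ and $0<s\le N$. At scale $\ep$ it sends $P$ to $(X+\ep y,t-\ep^2s)$.

Let $A\subset\ep\mathbb L_N\times\R$ and $A'\subset\ep'\mathbb L_N\times\R$. A \emph{common move} for $P\in A$ and $P'\in A'$ is a move which sends $P$ into $A$ at scale $\ep$, and sends $P'$ into $A'$ at scale $\ep'$.

\begin{theorem}\label{t.contact}
Given $m,N,T$, there is $\ep_0>0$ such that the following holds for all $\ep,\ep'\le\ep_0$ and all $A,A'$ as above with $A\subset\{|X|\le T,\ |t|\le T\}$. Suppose that some $P_0\in A$ and $P_0'\in A'$ have the same phase and $|P_0-P_0'|\le1/N$. Then there are $P\in A$ and $P'\in A'$ which have the same phase, satisfy $|P-P'|\le3/N$, and have no common move.
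\end{theorem}

When $\ep=\ep'$ one simply takes common moves until there are none left. When the scales differ, this procedure pulls the two points apart.

\subsection{Games and traps}
An \emph{arena} is a finite directed multigraph whose edges $e$ carry weights $a(e),b(e)\in\mathbb Q^m$ and $\tau(e)>0$. We extend the weights additively to paths. A \emph{position} is a triple $P=(q,X,t)$, where $q$ is a vertex and $(X,t)\in\R^m\times\R$. Given an integer exponent $n\ge0$ and a scale $\ep$, an edge $e$ from $q$ to $\tilde q$ sends $P$ to
\[P\oplus e=\big(\tilde q,\ X+a(e)+\ep b(e),\ t-\ep^n\tau(e)\big).\]

A \emph{rule} assigns to each position $P$ a family $\Fa_1(P)$ of sets of edges leaving $q$, closed under taking supersets. Let $\Fa_2(P)$ consist of the sets whose complements are not in $\Fa_1(P)$. One should think of $\Fa_i(P)$ as the sets in which player $i$ can force the next edge to lie. The family $\Fa_2(P)$ is also closed under supersets, and every member of $\Fa_1(P)$ meets every member of $\Fa_2(P)$.

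We call $P$ \emph{terminal} if one of the two families is empty. The other one then contains all sets, including $\emptyset$. A rule is \emph{$T$-bounded} if all positions with $|X|>T$ or $t<-T$ are terminal. No regularity in $(X,t)$ is assumed.

\begin{definition}
A set $\Ta$ of positions is a \emph{$\delta$-trap} for player $i$ if for every $P\in\Ta$ there is a position $\tilde P$, with the same vertex and within distance $\delta$ of $P$, such that
\[\{e:P\oplus e\in\Ta\}\in\Fa_i(\tilde P).\]
\end{definition}

\subsection{The winner does not depend on the scale}

\begin{proposition}\label{p.game}
Given an arena, an exponent $n$ and $T,\delta>0$, there is $\ep_0>0$ with the following property. For every $T$-bounded rule and every position $P_0$ with time $t_0\le T$, there is $i\in\{1,2\}$ such that $P_0$ lies in a $\delta$-trap for player $i$ at every scale $\ep\le\ep_0$.
\end{proposition}

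\begin{proof}
We may assume that $\delta\le1$. We may also assume that $P_0$ is not terminal, since otherwise $\{P_0\}$ is a trap. We argue by induction on $n$.

Let $n=0$, and first set $\ep=0$, so that $b$ plays no role. Each edge lowers $t$ by at least $\min\tau$. Backward induction therefore splits the positions into two complementary sets $\mathcal W_1,\mathcal W_2$, such that $P\in\mathcal W_i$ if and only if $\{e:P\oplus e\in\mathcal W_i\}\in\Fa_i(P)$. Let $P_0\in\mathcal W_i$ and $B=\max|b|/\tau$. For small $\ep$ the set
\[\{(q,X+\xi,t):(q,X,t)\in\mathcal W_i,\ -T-\max\tau\le t\le t_0,\ |\xi|\le\ep B(t_0-t)\}\]
is a $\delta$-trap at scale $\ep$.

Now let $n\ge1$.

\emph{Step 1: The game of lassos.} Follow along a path the pair consisting of the current vertex and the partial sum of $a$. Call the path \emph{simple} if these pairs are all distinct. Call it a \emph{lasso} if it is not simple, but becomes simple when its last edge is deleted. A lasso splits uniquely as $\pi_0c$, where $\pi_0$ is simple and $c$ is a nonempty closed path with $a(c)=0$.

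For $P=(q,X,t)$ and a path $\pi$ from $q$ to $\tilde q$, write $P+\pi=(\tilde q,X+a(\pi),t)$. A simple path or lasso is \emph{playable} from $P$ if $P+\pi'$ is nonterminal for each of its proper initial segments $\pi'$. These segments satisfy $|a(\pi')|\le2T$. Since $a$ is rational, playable paths have at most $J$ edges, where $J$ depends only on the arena and $T$.

Fix $P$, a player $i$ and a set $\mathcal L$ of lassos. We define \emph{good} playable paths by downward induction on the length. A lasso is good if it belongs to $\mathcal L$. A simple path $\pi$ is good if
\begin{equation}\label{e.good}
\{e:\pi e\text{ is playable and good}\}\in\Fa_i(P+\pi).
\end{equation}
By the same induction, a playable path is good for player $1$ and $\mathcal L$ if and only if it is not good for player $2$ and the complement of $\mathcal L$.

Let $\rho\in(0,1]$ be rational. We build a new arena on the same vertices. Its edges are the lassos $\pi_0c$ with at most $J$ edges, and its weights are
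\[a'(\pi_0c)=a(\pi_0)+\rho\,b(c),\qquad b'(\pi_0c)=b(\pi_0),\qquad\tau'(\pi_0c)=\rho\,\tau(c).\]
Let $\Fa_i'(P)$ consist of the sets $\mathcal L$ for which the empty path is good. By the last paragraph this defines a rule. It is $T$-bounded, because terminal positions remain terminal. The new arena does not depend on the rule, and neither the new arena nor the new rule depends on $\ep$.

By the induction hypothesis there is a player $i$ such that, for all $\ep$ below a threshold independent of the rule, $P_0$ lies in a $\delta/2$-trap $\Ta'$ for $i$ in the new game with exponent $n-1$. For each $P\in\Ta'$, fix $\tilde P$ within $\delta/2$ of $P$ such that the set $\mathcal L(P)$ of lassos sending $P$ into $\Ta'$ belongs to $\Fa_i'(\tilde P)$.

\emph{Step 2: A trap for the original game.} Below, the constants $C_1,C$ depend only on the original arena and $T$, and not on $\rho$. Take $\ep\le\rho$, and let $C_1$ bound $\tau(\pi_0)/\tau(c)$ and $\tau(c)+1$ over all edges $\pi_0c$ of the new arena. A \emph{memory} consists of:
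\begin{itemize}
\item a position $P=(q,X,t)\in\Ta'$ with $-T-C_1\le t\le t_0$;
\item a simple path $\pi$, playable from $\tilde P$, all of whose initial segments (including $\pi$) are good for $\tilde P$, $i$ and $\mathcal L(P)$;
\item a counter $\kappa_c\in[0,\rho)$ for each closed path $c$ with at most $J$ edges;
\item a lag $\theta$ with $0\le\theta\le C_1\ep\rho^{-1}(t_0-t)$.
\end{itemize}
If $\pi$ ends at $\tilde q$, the memory \emph{represents} the position
\begin{equation}\label{e.memory}
\Big(\tilde q,\ \ X+a(\pi)+\ep b(\pi)+\sum_c\kappa_cb(c),\ \ t-\theta-\ep^n\tau(\pi)-\ep^{n-1}\sum_c\kappa_c\tau(c)\Big).
\end{equation}
Let $\Ta$ be the set of represented positions. It contains $P_0$. The position \eqref{e.memory} is within $\delta/2+C\rho+C\ep/\rho$ of $\tilde P+\pi$. We choose first $\rho$ and then $\ep_0$ so that this is at most $\delta$.

The path $\pi$ satisfies \eqref{e.good} with $\tilde P$ in place of $P$. So it suffices to show that every $e$ for which $\pi e$ is playable and good sends \eqref{e.memory} into $\Ta$. If such an $e$ exists, then $\tilde P$ is nonterminal, and hence $t\ge-T-1$. We update the memory as follows.

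If $\pi e$ is simple, replace $\pi$ by $\pi e$. Otherwise $\pi e=\pi_0c\in\mathcal L(P)$, and we replace $\pi$ by $\pi_0$ and $\kappa_c$ by $\kappa_c+\ep$. Since $a(c)=0$, in both cases \eqref{e.memory} changes exactly by the action of $e$.

If now $\kappa_c\ge\rho$, we make a further change. We subtract $\rho$ from $\kappa_c$, move $P$ along the new edge $\pi_0c$, replace $\pi$ by the empty path, and add $\ep^n\tau(\pi_0)$ to $\theta$. By the choice of the new weights, this leaves \eqref{e.memory} unchanged. The new $P$ lies in $\Ta'$. The bound on $\theta$ persists, because $t$ has decreased by $\ep^{n-1}\rho\tau(c)$. Thus we again have a memory, and $\Ta$ is a $\delta$-trap.
\end{proof}

\subsection{Proof of Theorem \ref{t.contact}}
Let the vertices of the arena be the phases. From each vertex draw one edge for each move $(y,s)$, with weights $a=0$, $b=y$, $\tau=s$. Take $n=2$ and $\delta=1/N$. We regard points of $A$ and $A'$ as positions, with their phases as vertices.

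For $P\in A$, let $S(P)$ be the set of moves which send $P$ into $A$ at scale $\ep$. Declare a set to be in $\Fa_1(\tilde P)$ if it contains $S(P)$ for some $P\in A$ with the same vertex as $\tilde P$ and within $\delta$ of it. This rule is $(T+1)$-bounded. Let $\ep_0$ and $i$ be given by Proposition \ref{p.game}. We keep the rule fixed and use it at both scales.

Suppose that $i=2$, and let $\Ta\ni P_0$ be a trap at scale $\ep$. If $P\in A\cap\Ta$, then $S(P)\in\Fa_1(\tilde P)$ for every $\tilde P$ with the same vertex and within $\delta$ of $P$. Hence $S(P)$ meets $\{e:P\oplus e\in\Ta\}$, and some move sends $P$ into $A\cap\Ta$. This cannot go on forever, since time is bounded below on $A$. Therefore $i=1$.

Let $\Ta\ni P_0$ be a trap for player $1$ at scale $\ep'$, and let $\zeta=P_0'-P_0\in\R^{m+1}$. Suppose that $P'\in A'$ and $P'-\zeta\in\Ta$, where the translation keeps the vertex. This holds for $P'=P_0'$. By the definition of the rule, there is $P\in A$ with the same phase and with $|P-P'|\le3\delta$, such that every move in $S(P)$ sends $P'-\zeta$ into $\Ta$ at scale $\ep'$. If $P$ and $P'$ have a common move, it produces a new point $P'$ with the same two properties and an earlier time. All these points lie within $3\delta$ of the bounded set $A$. So the process stops, at a pair with no common move. \qed

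\section{Homogenization of the parabolic flow}\label{s.neumann}

\subsection{The comparison principle}

\begin{proof}[Proof of Theorem \ref{t.comp}]
Let $u_j\to u$ and $v_j\to v$ be solutions at scales $\ep_j$ and $\ep_j'$. Suppose that the maximum of $u-v$ over $\overline{D^+}\cap\{t\le T\}$ equals $4\mu>0$.

\emph{Step 1: Macroscopic contact.} Choose $\theta\in(0,1)$ so that $u-v\le\mu$ at all points with $t\le T$ and either $|x|\ge1-\theta$ or $t\le\theta$. Let $O=\overline{B_{1-\theta}^+}\times[\theta,T]$ and $O'=O\cap\{x_1=0\}$. For tangential vectors $k$ put $\psi(k,s)=\lambda(|k|^2+s^2)$, and define on $O$
\[w^\sharp(x,t)=\max_{|k|,|s|\le\theta/2}\big[w(x+k,t+s)-\psi(k,s)\big],\qquad w_\flat=-(-w)^\sharp.\]
Fix $\lambda$ so large that $u^\sharp-u\le\mu$ and $v-v_\flat\le\mu$. We also require that $\lambda\theta^2/16$ exceed by at least $1$ the oscillations of all $u_j$ and $v_j$ on $\{t\le T+1\}$.

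The function $u^\sharp-v_\flat+\mu x_1$ is a supremum of caloric functions. Its maximum $M$ over $O$ is at least $4\mu$, while it is at most $3\mu$ where $|x|=1-\theta$ or $t=\theta$. Thus $M$ is attained on $O'$. Adding to $v_j$ multiples of $\ep_j'$ which converge to $M$, we obtain
\begin{equation}\label{e.order}
u^\sharp-v_\flat\le-\mu x_1\quad\text{in }O.
\end{equation}
The contact set $\mathcal C=\{u^\sharp=v_\flat\}\subset O'$ is nonempty and lies in $\{|x|<1-\theta,\ t>\theta\}$.

We also need a bound in the normal direction. If $(x,t)\in O'$, $(x+\ell e_1,t)\in O$ and $0\le r\le\ell$, then
\begin{equation}\label{e.normal}
u_j^\sharp(x+re_1,t)\le u_j^\sharp(x,t)+r\Big[\frac{u_j^\sharp(x+\ell e_1,t)-u_j^\sharp(x,t)}\ell+\lambda d\ell\Big].
\end{equation}
Indeed, $\Xi(r,k,s)=u_j(x+re_1+k,t+s)-\psi(k,s)$ satisfies $(\pt_s-\Delta_{r,k})\Xi\le2\lambda d$. Where $|k|=\theta/2$ or $s=-\theta/2$, it lies below $u_j^\sharp(x,t)$ and $u_j^\sharp(x+\ell e_1,t)$. By the maximum principle, $\Xi$ is at most the linear interpolation of these two values plus $\lambda d\,r(\ell-r)$. The symmetric bound holds for $(v_j)_\flat$.

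\emph{Step 2: Microscopic contact.} On $O'$, let $\hat u_j(x,t)$ be the maximum of $u_j(x+k,t+s)-l$ over
\[k\in\ep_j\Z^{d-1},\qquad l\in\ep_j\Z,\qquad l\ge\psi(k,s),\qquad|k|,|s|\le\theta/2.\]
Then
\begin{equation}\label{e.lattice}
u_j^\sharp-C\ep_j\le\hat u_j\le u_j^\sharp\quad\text{on }O'.
\end{equation}
To see this, let $(k_*,s_*)$ maximize $\Xi(0,\cdot,\cdot)$, and let $k$ be a lattice point nearest to $k_*$. The second difference bound in Lemma \ref{l.reg} gives
\[\Xi(0,k,s_*)\ge2\Xi(0,k_*,s_*)-\Xi(0,2k_*-k,s_*)-C\ep_j\ge\Xi(0,k_*,s_*)-C\ep_j.\]
Define $\check v_j$ symmetrically, at scale $\ep_j'$. Then $\hat u_j\to u^\sharp$ and $\check v_j\to v_\flat$ uniformly on $O'$.

We apply Theorem \ref{t.contact} with $m=d$ and $X=(x',z)$. Writing $x=(0,x')$, and with $C$ a large constant, let
\begin{align*}
A&=\{(x',z,t)\in\ep_j\mathbb L_N\times\R:\ (x,t)\in O',\ -C\le z\le\hat u_j(x,t)\},\\
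A'&=\{(x',z,t)\in\ep_j'\mathbb L_N\times\R:\ (x,t)\in O',\ z\ge\check v_j(x,t)\}.
\end{align*}
For fixed $N$ and large $j$, there is an initial pair of phase zero near any point of the graph over $\mathcal C$. Choose $j=j(N)$ large and relabel, so that $N\to\infty$ and $N\max(\ep_j,\ep_j')\to0$ as $j\to\infty$. We obtain pairs $P_j\in A$ and $P_j'\in A'$ with the same phase and no common move, such that $|P_j-P_j'|\to0$.

By \eqref{e.order}, both sequences converge to a point of the graph of $u^\sharp$ over some $(x_0,t_0)\in\mathcal C$. The phases converge to some $q\in\R^d/\Z^d$. Fix $\ell>0$ so small that $(x_0+2\ell e_1,t_0)\in O$ and $2\lambda d\ell<\mu$, and set
\[\sigma=\frac{u^\sharp(x_0+\ell e_1,t_0)-u^\sharp(x_0,t_0)}\ell+\lambda d\ell,\qquad\sigma'=\frac{v_\flat(x_0+\ell e_1,t_0)-v_\flat(x_0,t_0)}\ell-\lambda d\ell.\]
By \eqref{e.order}, $\sigma'>\sigma$.

\emph{Step 3: Blow-up.} Write $P_j=(x_j',z_j,t_j)$ and $x_j=(0,x_j')$. Let $(k_j,s_j,l_j)$ attain $\hat u_j(x_j,t_j)$. After increasing $l_j$ by a multiple of $\ep_j$, the function
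\[U_j(y,s)=\ep_j^{-1}\big[u_j(x_j+k_j+\ep_jy,\ t_j+s_j+\ep_j^2s)-l_j-z_j\big]\]
satisfies $0\le U_j(0,0)<1$. By \eqref{e.lattice}, $(k_j,s_j)$ attains $u_j^\sharp(x_j,t_j)$ up to an error $C\ep_j$. In particular $|k_j|,|s_j|\le\theta/4$. The definition of $u_j^\sharp$ and \eqref{e.normal} now give
\[U_j(y,s)\le C+\sigma y_1+2\lambda k_j\cdot y+o(1)\]
uniformly on compact sets. By Lemma \ref{l.blowup}, $U_j$ converges to a caloric function $U$ on $\{y_1>0,\ s\le0\}$ with
\[\pt_1U=f(q+(y',U))\ \text{ on }\{y_1=0\},\qquad U(0,0)\ge0,\qquad U\le C+\sigma y_1+p\cdot y,\]
where $p=2\lambda\lim k_j$. In the same way, $v_j$ and $P_j'$ give a solution $V$ of the same problem, with
\[V(0,0)\le0,\qquad V\ge-C+\sigma'y_1+p'\cdot y.\]

The limit of $(k_j,s_j)$ attains $u^\sharp(x_0,t_0)$. Hence, for small tangential $y$,
\[u^\sharp(x_0+y,t_0)\ge u^\sharp(x_0,t_0)+p\cdot y-\lambda|y|^2.\]
Likewise $v_\flat(x_0+y,t_0)\le v_\flat(x_0,t_0)+p'\cdot y+\lambda|y|^2$. Together with \eqref{e.order}, these inequalities force $p=p'$.

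\emph{Step 4: Conclusion.} We claim that $U\le V$ on $\{y_1=0\}$. Otherwise there is an open set of triples $(y',\zeta,s)$, with $s>0$, on which
\[V(0,y',-s)<\zeta<U(0,y',-s).\]
For large $j$ this set contains a move for which the same inequalities hold with $U_j$ and $V_j$. The translate of $u_j$ which defines $U_j$ lies below $\hat u_j$, and the translate of $v_j$ which defines $V_j$ lies above $\check v_j$. So this is a common move for $P_j$ and $P_j'$, which is impossible.

Lemma \ref{l.liouville}, applied to $U-V+(\sigma'-\sigma)y_1$, now gives $V-U\ge(\sigma'-\sigma)y_1$. In particular $U(0,0)=V(0,0)=0$, and
\[0<\sigma'-\sigma\le\pt_1(V-U)(0,0)=f(q)-f(q)=0.\]
This contradiction completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t.hom}}
Let $H_\pm$ be the caloric functions with data $g$ on $\pt_p^+D$ and $\pt_1H_\pm=\pm\|f\|_\infty$ on $D'$. By even reflection of $H_\pm\mp\|f\|_\infty x_1$, they exist and are continuous on $\overline{D^+}$. The maximum principle gives $H_+\le u^\ep\le H_-$. Together with Lemma \ref{l.reg}, this makes the family $u^\ep$ locally equicontinuous on $\overline{D^+}$. By Theorem \ref{t.comp}, any two of its subsequential limits coincide. \qed

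\section{Homogenization of flame propagation}\label{s.flame}

By Lemma \ref{l.lip}, the solutions of \eqref{e.flame} satisfy
\begin{equation}\label{e.lip}
|\nabla u^\ep|\le L,\qquad|u^\ep(x,t)-u^\ep(x,s)|\le L(\ep+|t-s|^{1/2}).
\end{equation}
They therefore have subsequential limits, which are subcaloric, and are caloric where they are positive. By parabolic regularity, blow-ups that are bounded at the origin converge along a subsequence to a solution of
\begin{equation}\label{e.flame1}
\pt_sU=\Delta U-\Lambda(q+y)\beta(U)\quad\text{in }\R^d\times(-\infty,0]
\end{equation}
for some $q$.

\subsection{Barriers and slopes}

\begin{lemma}\label{l.barrier}
\begin{enumerate}[label=(\alph*)]
\item There is $c_1>0$ with the following property. If $\rho\ge\ep/c_1$ and $u^\ep<z_0\ep$ on $\overline B_\rho(x)\times\{t\}$, then $u^\ep<z_0\ep$ on $\overline B_{\rho/2}(x)\times[t,t+c_1\rho^2]$.
\item Let $U\ge0$ solve \eqref{e.flame1}. If $U(0,0)\ge z_0$, and $U\le z_0$ on $\{y\cdot e\le0\}\times(-\infty,0]$ for some unit vector $e$, then $U$ is unbounded.
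\end{enumerate}
\end{lemma}

\begin{proof}
For $c\ge0$, let $\phi_c=z_0$ on $(-\infty,0]$, and on $(0,\infty)$ let it solve $\phi_c''+c\phi_c'=(\min\Lambda)\beta(\phi_c)$ with $\phi_c'(0)=0$. These functions are nondecreasing, and $\phi_0$ grows linearly.

(a) Let $G$ be the radial function about $x$ which vanishes on $B_{\rho/2}(x)$, is harmonic outside this ball, and has slope $1$ on its boundary. Then $\ep\phi_0(G/\ep)$ is a supersolution of \eqref{e.flame}, and it is at least $c\rho$ on $\pt B_\rho(x)$. If $c_1$ is small, \eqref{e.lip} shows that it lies strictly above $u^\ep$ on the parabolic boundary of $B_\rho(x)\times(t,t+c_1\rho^2]$. Comparison gives the claim.

(b) Suppose that $U$ is bounded. Choose $c>0$ small and $R$ large so that $\phi_c(R)\ge\sup U$. The supersolution $\phi_c(y\cdot e+R-c(s+S))$ lies above $U$ at $s=-S$. Letting $S\to\infty$ gives $U\le z_0$. Then $U$ attains its maximum at the origin, which contradicts $\beta(z_0)>0$.
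\end{proof}

An \emph{ellipsoid} will be a set $\{(x,t):|x-\bar x|^2+b(t-\bar t)^2\le r^2\}$ with $b,r>0$. Its \emph{poles} are the two boundary points with $x=\bar x$. Write $\varrho(y,s)=(|y|^2+|s|)^{1/2}$ and $\mathcal R_\rho=\{\varrho\le\rho,\ s\le0\}$. Let $Y$ be a boundary point other than a pole, with spatial unit normal $e$. In coordinates $(y,s)$ centered at $Y$, the boundary lies locally in $\{|y\cdot e|\le C\varrho^2\}$.

\begin{lemma}\label{l.slope}
Let $v$ be a limit of solutions of \eqref{e.flame} which is positive inside an ellipsoid. Suppose that $v$ vanishes at a boundary point $Y$, not a pole, with inner spatial normal $e$. Then there is $\gamma>0$ such that
\[v(Y+(y,s))=\gamma\,y\cdot e+o(\varrho)\quad\text{for }y\cdot e\ge0,\ s\le0.\]
\end{lemma}

\begin{proof}
Solving a Dirichlet problem, we find a caloric function $G$ in the ellipsoid near $Y$, positive inside and zero on the boundary, with $v\ge cG$. By the Hopf lemma and boundary regularity we can normalize it so that $G=y\cdot e+o(\varrho)$. Let $\gamma_\rho$ be the infimum of $v/G$ over the part of $Y+\mathcal R_\rho$ inside the ellipsoid. As $\rho\downarrow0$, the numbers $\gamma_\rho$ increase to some $\gamma$, which is finite by \eqref{e.lip}.

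Every limit of $\rho^{-1}v(Y+(\rho y,\rho^2s))$ is therefore at least $\gamma\,y\cdot e$. Suppose that one is strictly larger somewhere in $\{y\cdot e>0,\ s<0\}$. Then, along a sequence $\rho\to0$, the nonnegative caloric function $v-\gamma_{C\rho}G$ is at least $c\rho$ on a cylinder of size $c\rho$ that precedes $Y$. The Hopf lemma, applied after rescaling, gives $\gamma\ge\gamma_{C\rho}+c'$. This is impossible as $\rho\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t.flame}}
Let $u_j\to u$ and $v_j\to v$ be solutions at scales $\ep_j$ and $\ep_j'$. We may assume that the sets $E_j=\{u_j\ge z_0\ep_j\}$ converge in the sense of Kuratowski to a closed set $E$. It contains $\{u>0\}$. Let $Z=\{v=0\}$.

\emph{Step 1: Macroscopic contact.} By Lemma \ref{l.barrier}(a), the sections of $E_j$ at time $t$ lie within $C(\sqrt t+\ep_j)$ of $\supp u_0$. Moreover, there is $C_0\ge8d$ such that $E$ and $Z$ both have the following property:
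\begin{equation}\label{e.past}
\text{each point $(x,t)$ of the set with $t>0$ is a limit of points $(x+y,t-s)$ of the set with }s>0,\ |y|^2\le C_0s.
\end{equation}
For $E$ this follows from Lemma \ref{l.barrier}(a). If it failed for $Z$, then $v$ would be positive and caloric on $\{(x+y,t-s):|y|^2\le8ds,\ 0<s\le s_0\}$. The function $s^{1/4}(8d-|y|^2/s)$ is subcaloric there with respect to the time $t-s$. Comparison would give $v(x,t-s)\ge cs^{1/4}$, contrary to \eqref{e.lip}.

Fix $\kappa<1/C_0$. For small $r>0$ let
\[\Oa=\{(k,s):|k|^2/r^2+s^2/(\kappa r^2)^2\le1\},\]
and let $\|\cdot\|$ be the norm with unit ball $\Oa$. Put $t_1=2\kappa r^2$. Choose $\theta<1$ with $u_0<\theta v_0$ on $\supp u_0$. If $r$ is small, then $u(X+\xi)<\theta v(X+\xi')$ whenever $X$ has time $t_1$, $\xi,\xi'\in\Oa$ and $X+\xi\in E$.

Let $t_0>t_1$ be the first time of a point $X$ for which $X+\Oa$ meets both $E$ and $Z$. Before this time, $v(\cdot+\xi')$ is caloric wherever $u(\cdot+\xi)>0$. The maximum principle gives
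\begin{equation}\label{e.theta}
u(\cdot+\xi)\le\theta v(\cdot+\xi')\quad\text{for }t_1\le t\le t_0\text{ and }\xi,\xi'\in\Oa.
\end{equation}
If $t_0=\infty$ for all small $r$, then $u\le v$. So assume that $t_0<\infty$. Call $X_0$ a \emph{center} if it has time $t_0$ and there are $\xi,\xi'\in\Oa$ with $X_0+\xi\in E$ and $X_0+\xi'\in Z$.

We claim that any such $\xi=(k,s)$ and $\xi'=(k',s')$ lie on $\pt\Oa$, are not poles, and satisfy $k/|k|=-k'/|k'|$. The ellipsoids $X_0+\xi+\Oa$ and $X_0+\xi'+\Oa$ both contain $X_0$, and they are disjoint for $t_1\le t<t_0$.

If $\xi$ or $\xi'$ is the upper pole, then \eqref{e.past} and $\kappa<1/C_0$ allow us to replace it by an interior point of $\Oa$. After this replacement, $X_0$ is not the lower pole of either ellipsoid. Hence each ellipsoid contains a segment going from $X_0$ strictly into the past. If $X_0$ were an interior point or the upper pole of one ellipsoid, that ellipsoid would meet the segment of the other. This excludes interior points and both poles for $\xi$ and $\xi'$. Finally, the sections of the two ellipsoids at time $t_0$ are balls with disjoint interiors and a common boundary point. This proves the claim. We write $e=k/|k|$.

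\emph{Step 2: Growth of $u_j$.} Let $X_j$ converge to a center, and let $\eta_j$ be a vector of least norm with $X_j+\eta_j\in E_j$. By Step 1, $\eta_j$ converges to a point of $\pt\Oa$ which is not a pole. A blow-up limit of $u_j$ at $X_j+\eta_j$ therefore equals $z_0$ at the origin, and is at most $z_0$ on a half-space for all $s\le0$. By Lemma \ref{l.barrier}(b), it is unbounded.

\emph{Step 3: Microscopic contact.} Let $H\ge1+L\sqrt d$ be an integer, let $\Oa_\ep=\Oa\cap(\ep\Z^d\times\R)$, and set
\[\hat u_j(X)=\max_{\xi\in\Oa_{\ep_j}}u_j(X+\xi),\qquad\check v_j(X)=\min_{\xi\in\Oa_{\ep_j'}}v_j(X+\xi).\]
We use Theorem \ref{t.contact} with $m=d+1$ and with $N$ a multiple of $H+1$. A height $z\in[z_0,H]$ is stored in the last spatial coordinate as $\ep z/(H+1)$, so that points with the same phase have the same height. Among the lattice points $(x,z,t)$ with $z_0\le z\le H$ and $t_1\le t\le t_0$, let $A$ consist of those with $\ep_jz\le\hat u_j(x,t)$. Let $A'$ consist of those, at scale $\ep_j'$, with $\ep_j'z\ge\check v_j(x,t)$.

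We check that there is an initial pair. Fix a center $X_0$. By Step 2 and \eqref{e.lip}, there are points of $\ep_j\Z^d\times\R$ with $u_j\ge H\ep_j$ which converge to a point $X_0+\xi\in E$ with $\xi\in\Oa$. Next, a point $X_0+\xi'\in Z$ with $\xi'\in\Oa$ is a limit of points with $v_j\le\ep_j'$. Otherwise $v$ would be caloric near it, and the strong maximum principle would make $v$ vanish somewhere inside $X_0+\Oa$. By \eqref{e.lip}, $X_0+\xi'$ is also a limit of points of $\ep_j'\Z^d\times\R$ with $v_j\le H\ep_j'$. Since $\xi$ and $\xi'$ are not poles, we can subtract elements of $\Oa_{\ep_j}$ and $\Oa_{\ep_j'}$ to get points at time $t_0$ which converge to $X_0$. With height $H$, they form an initial pair.

Let $N\to\infty$ slowly, as in Section \ref{s.neumann}. We obtain pairs with the same phase and no common move, located at points $X_j,X_j'$ and at a common height $z_j$. The points $X_j$ and $X_j'$ converge to a center, which we now call $X_0$.

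We claim that, for some constant $C$,
\begin{equation}\label{e.clear}
v_j>\ep_j'\quad\text{in }X_j'+(1-C\ep_j')\Oa.
\end{equation}
If not, there are $\zeta_j$ with $v_j(X_j'+\zeta_j)\le\ep_j'$ and $(1-\|\zeta_j\|)/\ep_j'\to\infty$. By \eqref{e.lip}, the blow-ups of $\check v_j$ at $X_j'$ are then at most $H$ on any compact set, for large $j$. On the other hand, the vectors $\eta_j$ of Step 2 satisfy $\|\eta_j\|\le1$. Rounding their spatial components toward zero gives elements of $\Oa_{\ep_j}$. By Step 2, the blow-ups of $\hat u_j$ at $X_j$ exceed $H$ on a fixed open subset of $\{s<0\}$. This yields a common move to height $H$, a contradiction.

\emph{Step 4: Slopes at infinity.} Let $\xi_j\in\Oa_{\ep_j}$ have least norm subject to $u_j(X_j+\xi_j)\ge\ep_jz_j$. By \eqref{e.lip}, $u_j\le C\ep_j$ on the ellipsoid $\Oa_j=X_j+\|\xi_j\|\Oa$. Choose also $\xi_j'\in\Oa_{\ep_j'}$ with $v_j(X_j'+\xi_j')\le\ep_j'z_j$. The limits $\xi,\xi'$ of these vectors are as in Step 1. The blow-ups of $u_j$ at $X_j+\xi_j$ and of $v_j$ at $X_j'+\xi_j'$ converge to solutions $U,V\ge0$ of \eqref{e.flame1}. They have the same $q$, and $U(0,0)\ge V(0,0)$.

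Let $\gamma$ be the slope of $v$ at $X_0+\xi'$ given by Lemma \ref{l.slope}. By \eqref{e.theta}, and because $u=0$ in $X_0+\Oa$,
\[u(X_0+\xi+(y,s))\le\theta\gamma(y\cdot e)_++o(\varrho)\quad\text{for }s\le0.\]
Fix $\theta\gamma<\alpha<\alpha'<\gamma$. We claim that
\begin{equation}\label{e.far}
U\le C+\alpha(y\cdot e)_+,\qquad V\ge\alpha'y\cdot e-C.
\end{equation}

Choose $\nu>0$ with $2d\nu\le\min(\alpha-\theta\gamma,\gamma-\alpha')$. Use coordinates centered at $X_j+\xi_j$, and let $e_j\to e$ be the outer spatial normal of $\Oa_j$ there. On $\mathcal R_\rho$ the function
\[\phi_j=\alpha\,y\cdot e_j+\frac\nu\rho\big(\varrho^2-2d(y\cdot e_j)^2\big)\]
is supercaloric. Outside $\Oa_j$ we have $y\cdot e_j\ge-C\varrho^2$. For small $\rho$ it follows that
\[\phi_j\ge\theta\gamma(y\cdot e_j)_++\frac\nu{2\rho}\varrho^2\quad\text{on }\mathcal R_\rho\setminus\Oa_j.\]
Fix $\rho$ small. For large $j$ we then have $u_j\le\phi_j+C\ep_j$ on the parabolic boundary of $\mathcal R_\rho\setminus\Oa_j$, and hence throughout this set. Blowing up gives the first bound in \eqref{e.far}.

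For the second bound, let $\Oa_j'=X_j'+\min(\|\xi_j'\|,1-C\ep_j')\Oa$. By \eqref{e.clear}, $v_j$ is caloric in $\Oa_j'$. Center the coordinates at a point of $\pt\Oa_j'$ which has the same time as $X_j'+\xi_j'$ and is within $C\ep_j'$ of it. Let $e_j'\to e$ be the inner spatial normal there. The function
\[\alpha'y\cdot e_j'-\frac\nu\rho\big(\varrho^2-2d(y\cdot e_j')^2\big)\]
is subcaloric. For small $\rho$, it is nonpositive on $\mathcal R_\rho\cap\pt\Oa_j'$, and it is at most $\gamma(y\cdot e_j')_+-\nu\varrho^2/(2\rho)$ on $\mathcal R_\rho\cap\Oa_j'$. So it lies below $v_j$ on $\mathcal R_\rho\cap\Oa_j'$ for large $j$. Blowing up, and using $V\ge0$, completes the proof of \eqref{e.far}.

\emph{Step 5: Conclusion.} There is no common move. Hence no point with $s<0$ satisfies all of $U>V$, $U>z_0$ and $V<H$. On the set $\{U>V\}$, the two functions are therefore both at most $z_0$ or both at least $H$. In either case $\beta(U)\ge\beta(V)$, so $(U-V)_+$ is subcaloric.

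By \eqref{e.far}, $(U-V)_+$ is bounded and vanishes when $y\cdot e$ is large. Lemma \ref{l.liouville} gives $U\le V$. Since $U(0,0)\ge V(0,0)$, the strong maximum principle gives $U\equiv V$. This contradicts \eqref{e.far}, and so $u\le v$.

It remains to deduce (i) and (ii). Let $\overline u$ and $\underline u$ denote the pointwise upper and lower limits as $\ep\to0$. They are continuous by \eqref{e.lip}, and it suffices to show that they agree. In case (i) we have proved that $\overline u_h\le\underline u_{h'}$ for $h<h'$. Thus $\overline u_h=\underline u_h$ at every point of continuity of the finite nondecreasing function $h\mapsto\iint e^{-t}\underline u_h\,dx\,dt$. In case (ii), the function $\lambda u^\ep(x/\lambda,t/\lambda^2)$ solves \eqref{e.flame} at scale $\lambda\ep$. Hence $\overline u(x,t)\le\lambda\underline u(x/\lambda,t/\lambda^2)$, and we let $\lambda\downarrow1$. \qed

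\section{A special case exhibiting rate dependence}\label{s.example}

In this section $d=2$. It is convenient to construct a $2\Z^2$-periodic $f$, which only changes $\ep$ by a factor of $2$. A \emph{unit scale solution} solves \eqref{e.main} with $\ep=1$ on a rescaled domain. For bounded $\phi$ on $\R$, let $\mathcal P\phi$ be its bounded harmonic extension to $\{x_1>0\}$, and let
\[\mathcal N\phi(x)=\pt_1\mathcal P\phi(0,x)=\frac1\pi\int_0^\infty\frac{\phi(x+y)+\phi(x-y)-2\phi(x)}{y^2}\,dy.\]

We use three facts from \cite{FH}.
\begin{itemize}
\item $Q_*(p)\le\avg f$, where $\avg f$ is the mean of $f$ (Theorem 3.11).
\item If a stationary unit scale supersolution stays at bounded distance from $\mu x_1+px_2$, then $Q^*(p)\ge\mu$ (Definition 3.5 and the definition of $Q^*$).
\item The energy minimizing steady states of \eqref{e.main} with fixed continuous Dirichlet data converge uniformly to the harmonic function with these data and with $\pt_1u=\avg f$ (Lemma 3.2).
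\end{itemize}

\subsection{The medium}
Fix a smooth function $\gamma$ which vanishes on $(-\infty,-\frac12]$, has $\gamma'>0$ on $(-\frac12,\frac12)$, is concave on $[0,\infty)$, and satisfies $\gamma(x)+\gamma(-x)=2$. Since $\gamma-1$ is odd and concave on $[0,\infty)$, its second differences at any $x>0$ are nonpositive, and they are negative for large $y$. Thus $\mathcal N\gamma<0$ on $(0,\infty)$. Choose $\sigma_0\in(0,\frac14)$ so that
\[\mathcal N\gamma\le-4\sigma_0\quad\text{on }\{\gamma\ge\tfrac32\}\cap[0,\tfrac12],\]
and let $M=1+\sup|\mathcal N\gamma|$.

Let $\Gamma\subset\R^2$ be the union of:
\begin{itemize}
\item the horizontal lines $\R\times\Z$;
\item the translates by $2\Z^2$ of the arc $\{(x,\gamma(x)):x\ge-\frac12,\ \gamma(x)\le\frac32\}$;
\item the images of these arcs under $(x,z)\mapsto(-x,z+1)$.
\end{itemize}
For a small $\eta>0$, to be chosen last, set
\[f(x,z)=M\big(1-\operatorname{dist}((x,z),\Gamma)/\eta\big)_+.\]
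Then $f(-x,z+1)=f(x,z)$. So $U(x_1,-x_2,t)+1$ is a unit scale solution whenever $U$ is. We take $\eta$ small enough that $\avg f<\sigma_0$.

\begin{lemma}\label{l.stairs}
There is $\kappa_0>0$, independent of $\eta$, with the following property. If $b\in C^{1,1}(\R)$ satisfies $0\le b'\le\kappa_0$ and $|b''|\le\kappa_0$, then there is a smooth $S$ with
\[|S-b|\le2\qquad\text{and}\qquad\mathcal N(S-b)(x)+3\sigma_0\le f(x,S(x)).\]
\end{lemma}

\begin{proof}
For each odd value $2i+1$ taken by $b$, choose $\xi_i\in2\Z$ within distance $1$ of a point where it is taken. These points are at least $2/\kappa_0-2$ apart. Let $S=2i+\gamma(\cdot-\xi_i)$ within distance $\frac12$ of $\xi_i$, and let $S$ be locally constant elsewhere. If $b$ takes no odd value, let $S$ be the nearest even integer. Then $|S-b|\le2$.

Split the integral defining $\mathcal N$ at $y=\kappa_0^{-1/2}$. Up to an error $C\kappa_0^{1/2}\le\sigma_0$, the value $\mathcal N(S-b)(x)$ equals $\mathcal N\gamma(x-\xi_i)$ if some $\xi_i$ is within $\kappa_0^{-1/2}+1$ of $x$, and equals $0$ otherwise. If $(x,S(x))\in\Gamma$, the inequality holds because $f=M$ there. If not, then $\frac32<\gamma(x-\xi_i)<2$ for some $i$. In that case the left side is nonpositive, while $f\ge0$.
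\end{proof}

Let $\kappa=\min(\kappa_0/4,\sigma_0^2/8)$. For $0\le p\le4\kappa$, apply the lemma to $b(x)=px$. It gives the stationary supersolution $3\sigma_0x_1+px_2+\mathcal P(S-b)$. The symmetry of $f$ covers negative $p$. This proves Theorem \ref{t.rate}(i).

\subsection{The upper bound on the speed}
Let $K=1+2\operatorname{Lip}f$, $B=K^2+1$ and $W=w/\ep$. Write $\Phi(x)=\ep^{-1}\Phi_w(\ep x)$, which is superharmonic.

Let $U$ be a unit scale solution in $B_{1/\ep}^+\times[0,W/(2B)]$. Suppose that $U\le\Phi+h$ initially and on the curved boundary, for some $h\in\R$. We claim that, if $\ep$ is small, then
\begin{equation}\label{e.step}
U\le\Phi+h+5\quad\text{for }0\le t\le W/(2B).
\end{equation}

Let $b(x_2)=\Phi(0,x_2)+h+2$ on $[-W,1/\ep]$, and extend it as a $C^1$ function which is affine on each side. With $S$ from Lemma \ref{l.stairs}, put
\[\Sigma=\Phi+h+2+\mathcal P(S-b),\qquad\phi=6(1+e^{-Kx_1})e^{Bt-x_2-W}.\]
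On $\{x_2\ge-W\}$, the function $\Sigma$ is a stationary supersolution, and it lies between $\Phi+h$ and $\Phi+h+4$. The function $\phi$ is supercaloric, and $\pt_1\phi=-\frac K2\phi$ on $\{x_1=0\}$. Hence $\Sigma+\phi$ is also a supersolution.

We have $\phi\ge6$ on $\{x_2=-W\}$. So, for as long as $U\le\Phi+h+6$, comparison gives $U\le\Sigma+\phi$ on $\{x_2\ge-W\}$. On $\{x_2\ge0\}$ we have $\phi\le12e^{-W/2}\le1$, and thus $U\le\Phi+h+5$ there. By the symmetry of $f$, the same bound holds on $\{x_2\le0\}$. Now \eqref{e.step} follows by continuity in time.

In the original variables, \eqref{e.step} allows a rise of at most $5\ep$ in each time interval of length $\ep w/(2B)$. Iterating it and letting $\ep\to0$, we see that $\Phi_w+Vt$ is an upper barrier for $V\ge10B/w$.

Let $u$ be the effective solution in Theorem \ref{t.rate}(ii). Since $g\le\Phi_w$ in $B_1^+$, we get $u(0,t)\le2\kappa w^2+10Bt/w$. The choice $w=t^{1/3}$ gives the upper bound in (ii).

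\subsection{The lower bound on the speed}
Fix a large $R$ and a smooth cutoff $0\le\chi\le1$ on $[0,\infty)$, with $\chi=1$ near $0$, $\chi=0$ on $[R,\infty)$ and $2|\chi''|\le\sigma_0/(8R)$. Fix also a smooth nonincreasing function $k$, equal to $\frac34$ near $-\infty$ and to $-\frac14$ near $+\infty$, such that $k'<0$ where $k=0$ and
\[|k'|+|k''|<\min\Big(\frac{\sigma_0}{8R},\ \min_{\{3/4\le\gamma\le3/2\}}\gamma'\Big).\]

Every translate of the graph of $k$ in the $x$ direction is transversal to every line and arc of $\Gamma$. Indeed, at heights in $[-\frac14,\frac34]$, the set $\Gamma$ consists of the line $z=0$, of increasing arcs whose slope vanishes only at height $0$, and of decreasing arcs which are steeper than $k$. The next lemma says that thin obstacles cannot stop a transversal contact line.

\begin{lemma}\label{l.transversal}
The following holds if $\eta$ is small. Let $\Psi$ be subcaloric in a backward unit half-cylinder centered on $\{x_1=0\}$. Suppose that $\pt_1\Psi=\sigma_0/4$ and $\Psi=k(x_2-t+\xi)$ on $\{x_1=0\}$, for some $\xi$. Then $\Psi$ cannot touch a unit scale solution from below at the center of this half-cylinder.
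\end{lemma}

\begin{proof}
Suppose that it does along a sequence $\eta\to0$. We may place the center at $(0,a_\eta,0)$ with $a_\eta\to a$, and assume that $\xi$ converges, since $k$ is constant outside a bounded interval. Let $Y=U-\Psi$, where $U$ is the solution. Then $Y\ge0$ is supercaloric and vanishes at the center.

By transversality of the limiting graph, there are $c>0$ and $r_0\in(0,\frac18)$ with the following property. For each fixed $r\le r_0$ and all small $\eta$, we have $f(x_2,z)=0$ whenever
\[r\le x_2-a_\eta\le3r,\qquad-r^2\le t\le0,\qquad0\le z-\Psi(0,x_2,t)\le cr.\]
For such $(x_2,t)$, it follows that $\pt_1Y=-\sigma_0/4$ wherever $Y\le cr$.

Let $\omega$ be caloric in $(0,1)\times(1,3)\times(-1,0]$, with zero data except on $\{x_1=0\}$. There let it equal a nonzero, nonnegative function in $C_c^\infty((1,3)\times(-1,0))$. Normalize it so that $\omega\le c$, and so that $|\pt_1\omega|<\sigma_0/4$ on the support of this datum. Let
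\[\omega_r=r\,\omega\big(x_1/r,\ (x_2-a_\eta)/r,\ t/r^2\big).\]
Then $Y\ge\omega_r$. Otherwise $Y-\omega_r$ would have a negative minimum on $\{x_1=0\}$, at a point where $Y<\omega_r\le cr$. At that point $\pt_1(Y-\omega_r)<0$, which is impossible.

Fix $J$, and use this bound for $r=4^{-l}r_0$ with $1\le l\le J$. The boundary values of these $\omega_r$ have disjoint supports. Let $G$ be the caloric extension of their sum to the half-plane. On the parabolic boundary of the unit half-cylinder, away from $\{x_1=0\}$, we have $G\le Cx_1$ with $C$ independent of $J$. Hence $Y\ge G-Cx_1$ in the half-cylinder.

By scaling, each of the $J$ terms contributes the same positive amount $c'$ to $\pt_1G$ at the center. Thus $M\ge\pt_1Y\ge c'J-C$ at the center. This is false for large $J$.
\end{proof}

We now fix $\eta$. Let $u^\ep\to u$ be the solutions with data $g$. The energy minimizing steady states for $f+\sigma-\avg f$ with data $g$ converge uniformly to $g$, and they are subsolutions for $f$. Lowering them by suitable multiples of $2\ep$ and comparing, we obtain $u\ge g$.

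Let $0<w\le\frac12$, $W=w/\ep$ and $\Theta=4W$. For $|x_2|\le W$ and $i\Theta\le t\le(i+1)\Theta$, with $i=0,1,\dots$, define
\[\varphi(x_2,t)=i+k\big((-1)^ix_2+2W-(t-i\Theta)\big).\]
For small $\ep$ this function is smooth, and $|\varphi-t/\Theta|\le2$. It describes steps which cross the interval alternately from the left and from the right. Set
\[\Psi=\frac t\Theta+\chi(x_1)\Big(\varphi-\frac t\Theta\Big)+\frac{\sigma_0}2x_1+\frac{x_1^2}\Theta+\frac{\sigma_0}{8R}\big[(R-x_1)_+^2-R^2\big].\]
On $\{x_1=0\}$ we have $\Psi=\varphi$ and $\pt_1\Psi=\sigma_0/4$. The choices of $\chi$ and $k$ give $\Delta\Psi-\pt_t\Psi\ge1/\Theta$.

In the original variables, $\Psi$ is within $O(\ep)$ of
\[\Psi_0=\frac t{4w}+\frac{\sigma_0}2x_1+\frac{x_1^2}{4w}.\]
On the box $\{0\le x_1\le\sigma_0w,\ |x_2|\le w,\ 0\le t\le4\kappa w^3\}$ we have
\[g-\Psi_0\ge\frac{\sigma_0}8x_1+\kappa x_2^2-\frac t{4w}.\]
The right side is nonnegative on the faces $t=0$, $|x_2|=w$ and $x_1=\sigma_0w$.

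Fix $\delta>0$, and lower $\Psi$ by an even integer within $2$ of $\delta/\ep$. For small $\ep$, it then lies strictly below the rescaled solution in a neighborhood of these three faces, of size independent of $\ep$ in the original variables. A first touching point cannot lie in $\{x_1>0\}$, by the strong maximum principle. It cannot lie on $\{x_1=0\}$ either, by Lemma \ref{l.transversal} and the symmetries of $f$. Letting $\ep\to0$ and then $\delta\to0$, we get $u\ge\Psi_0$ in the box. In particular
\begin{equation}\label{e.lower}
u(0,4\kappa w^3)\ge\kappa w^2\qquad\text{for }0<w\le\tfrac12.
\end{equation}
This is the lower bound in Theorem \ref{t.rate}(ii).

Finally, let $w\le\frac14$ and $0\le V<1/(16w)$. By \eqref{e.lower} with $2w$ in place of $w$, at time $t=32\kappa w^3$ we have
\[u(0,t)\ge4\kappa w^2>\Phi_w(0)+Vt.\]
Since $u=g\le\Phi_w+Vt$ on $\pt_p^+D$, the function $\Phi_w+Vt$ is not an upper barrier. This completes the proof of Theorem \ref{t.rate}. \qed

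\appendix
\section{Some regularity estimates}\label{s.app}

\begin{lemma}\label{l.reg}
For a locally uniformly bounded family of solutions of \eqref{e.main}, on each compact subset of $D^+\cup D'$,
\begin{equation}\label{e.reg}
|\pt_1u|\le C,\qquad|D^2u|+|\pt_tu|\le C/x_1.
\end{equation}
In particular the family is equicontinuous there, and $|u(x+k,t)+u(x-k,t)-2u(x,t)|\le C|k|$ for small tangential $k$.
\end{lemma}

\begin{proof}
Subtract from $u$ the single layer heat potential whose Neumann data are $\pt_1u$ times a cutoff. This potential and its normal derivative are bounded. Where the cutoff equals $1$, the difference is smooth by even reflection. So $\pt_1u$ is a locally bounded caloric function, and interior estimates give $|D^2\pt_1u|+|\pt_t\pt_1u|\le C/x_1^2$. Integrating in $x_1$ from a fixed height yields \eqref{e.reg}.

The last two assertions follow by comparing $u$ at height $x_1$ with $u$ at height $x_1+r$, where $r$ is the size of the increment.
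\end{proof}

\begin{lemma}\label{l.blowup}
Let $u_j$ be locally uniformly bounded solutions of \eqref{e.main} at scales $\ep_j\to0$, and let $(x_j,t_j)$ lie in a compact subset of $D'$. Let $U_j$ be the blow-ups of $u_j-z_j$ at these points, and suppose that $(x_j',z_j)/\ep_j\to q$ modulo $\Z^d$. Assume that $U_j(0,0)$ is bounded, and that the $U_j$ are locally uniformly bounded above, or below. Then a subsequence converges locally uniformly on $\{y_1\ge0,\ s\le0\}$ to a caloric function $U$. The derivative $\pt_1U$ is continuous up to $\{y_1=0\}$, where it equals $f(q+(y',U))$.
\end{lemma}

\begin{proof}
The bounds \eqref{e.reg} are invariant under blow-up, so $U_j(e_1,0)$ is bounded. The one-sided bound and the bound on $D^2U_j$ then control $\nabla U_j(e_1,0)$. Now \eqref{e.reg} gives local equicontinuity up to the boundary. The functions $\pt_1U_j$ are bounded and caloric, and their boundary values converge locally uniformly. By the usual boundary barriers, they converge locally uniformly up to $\{y_1=0\}$.
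\end{proof}

\begin{lemma}\label{l.lip}
The estimates \eqref{e.lip} hold with $L$ depending only on $d$, $\Lambda$, $\beta$ and the Lipschitz constant of the initial data.
\end{lemma}

\begin{proof}
Estimates of this kind go back to \cite{CV}; we include a short proof. Rescale to $\ep=1$, and let $L_T=\sup_{t\le T}|\nabla u|$. By Duhamel's formula, $L_T$ is finite and $L_1\le C$.

For $1\le t\le T$, let $h=e^\Delta u(\cdot,t-1)$. Then $\|u(\cdot,t)-h\|_{C^1}\le C$ and $|D^2h|\le CL_T$. Since $h\ge0$, it follows that $|\nabla h|^2\le CL_Th$. Thus $|\nabla u|\le C(1+\sqrt{L_T})$ on $\{u\le1\}$. On $\{u>1\}$ the gradient is caloric. The maximum principle gives $L_T\le C(1+\sqrt{L_T})$, so $L_T$ is bounded.

For the estimate in time, return to the original variables and let $\rho=|t-s|^{1/2}$. On a time interval during which $u^\ep>\ep$ in $B_\rho(x)$, a smooth average of $u^\ep$ over this ball has time derivative at most $C/\rho$ in absolute value. So $u^\ep(x,\cdot)$ oscillates by at most $C\rho$ on any such subinterval of $[s,t]$. At all other times, $0\le u^\ep(x,\cdot)\le\ep+C\rho$. Together these facts give the estimate.
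\end{proof}

\end{document}
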